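\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{times}
\newtheorem{theorem}{\bf Theorem}
\newtheorem{lemma}[theorem]{\bf Lemma}
\newcommand{\F}{{\mathbb F}}
\newcommand{\PG}{\mathrm{PG}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\adj}{\operatorname{adj}}
\newcommand{\m}{\mathfrak m}

\begin{document}

\title{On large arcs in planes of odd order}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that there is an absolute constant $c>0$ such that, for every odd $q$, an arc of $\PG(2,q)$ with at least $(1-c)q+2$ points is contained in a conic or in one of Kestenband's cyclic arcs of size $q-\sqrt q+1$.
\end{abstract}

\section{Introduction}

Let $q$ be a power of an odd prime $p$. An {\em arc} of $\PG(2,q)$ is a set of points with no three on a line, and it is {\em complete} if no point can be added to it. Among the sets of a given size $n\leqslant q+1$, the arcs are exactly those with the fewest odd secants \cite{BBFT}. S.~Ball and B.~Csajb\'ok \cite{BC} proved that for $n=q+2$ a conic with one further point is extremal, up to an additive constant. Here we ask what the extremal sets are when $n$ is smaller than $q+1$. This is the problem of classifying large arcs, which goes back to B.~Segre.

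Segre \cite{Segre} proved that an arc of size $q+2-t$ lies on a conic if $t$ is less than about $\frac14\sqrt q$. Ignoring lower order terms, this range was extended to $\frac12\sqrt q$ for $p\geqslant5$ by J.~W.~P.~Hirschfeld and G.~Korchm\'aros \cite{HK}, to $\frac14\sqrt{pq}$ for non-square $q$ by J.~F.~Voloch \cite{V2}, and to $\sqrt q-\sqrt q/p$ for square $q$ by S.~Ball and M.~Lavrauw \cite{BL}. For prime $q$, Voloch \cite{V1} reached $q/45$. See \cite{survey} for a survey. The recent work on the MDS conjecture in \cite{CH,Fan} concerns the maximum size of arcs in higher dimensions.

When $q$ is a square there is a second example. Identify the points of $\PG(2,q)$ with the cyclic group $\F_{q^3}^*/\F_q^*$. A coset of the subgroup of order $q-\sqrt q+1$ is a complete arc \cite{Kes,FHT,BS}. We call any set projectively equivalent to it a {\em Kestenband arc}. The $\sqrt q$ conjecture, see \cite[Section 2]{BL}, asserts that for $q\neq9$ every larger arc lies on a conic. We shall prove that these two examples account for all arcs in a range linear in $q$, over every field of odd order.

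\begin{theorem}\label{main}
There is an absolute constant $c>0$ with the following property. If $q$ is odd and $t\leqslant cq$, then an arc of $\PG(2,q)$ of size $q+2-t$ is contained in a conic, or $q$ is a square and it is contained in a Kestenband arc.
\end{theorem}

Thus, for large odd squares $q$, the $\sqrt q$ conjecture holds, the second largest complete arc is unique, and the third largest has fewer than $(1-c)q+2$ points. For odd non-squares the last bound holds for the second largest complete arc. The order of magnitude of the range is best possible, since cubic curves contain arcs of size about $q/2$ \cite{Zir}. We do not compute a value of $c$.

As in \cite{BC}, the starting point is Segre's lemma of tangents. We expand Segre's envelope to second order along the lines dual to the points of the arc. This attaches a conic to each line of the plane, with coefficients which are $p$-th powers. The last step of the construction is the classical converse of the Reiss relation, see \cite[Chapter 5]{GH}, proved in the manner of the proof of Segre's theorem in \cite{BL}. Conics with $p$-th power coefficients already occur, as osculating conics of the envelope, in the St\"ohr--Voloch approach of \cite{V2,HK}. We then find a subfield $\F_s$, with $q=s^h$, and show that the relevant tangents at a point of the arc form an $\F_s$-linear set, a conclusion familiar from the direction problem \cite{BBBSS}. Finally, the Chevalley--Warning theorem forces $h\leqslant2$.

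\section{Arcs with few tangents.}

Let $A$ be an arc of size $q+2-t$, where $t\leqslant cq$, and let $k$ be the algebraic closure of $\F_q$. We first fix a sufficiently large absolute constant $s_0$ and then take $c$ sufficiently small. Constants implied by $O(\cdot)$ depend on $s_0$ only. Powers of vectors are taken coordinatewise, and $C[v]=v^TCv$ for a square matrix $C$. A {\em rational point} is a point defined over $\F_q$.

Let $\xi$ be the coordinate vector of the dual plane and put $\eta=\xi^q$. Represent each $x\in A$ by a fixed vector. Let $\ell_x=x\cdot\xi$, let $L_x$ be the line $\ell_x=0$, and let $R=\prod_{x\in A}\ell_x$. A {\em node} is a point on two of the lines $L_x$.

Forms of the same degree, given on some of the lines $L_x$ and agreeing at the nodes, can be {\em glued}: they are the restrictions of a single ternary form. Indeed, suppose a form has the right restriction to all the lines but one. Since no three lines are concurrent, the error on the last line is divisible by the product of the other $\ell_x$, so it can be corrected.

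On $L_x$ we have $\xi\times\eta=M_x\,x$, where $M_x$ is a form of degree $q+1$ vanishing at the rational points of $L_x$. Hence $f_x=M_x/(R/\ell_x)$ is a form of degree $t$ on $L_x$. Its zeros are simple, and they are the tangents to $A$ at $x$. The following lemma is due to Segre \cite{Segre}.

\begin{lemma}\label{envelope}
At the node $L_x\cap L_y$ we have $f_x=-f_y\neq0$. There is a form $\Phi$ of degree $2t$, which is not a square, such that $\Phi=f_x^2$ on $L_x$ for all $x\in A$.
\end{lemma}

\begin{proof}
In a basis beginning with $x,y$, the forms $M_x/\ell_y$ and $M_y/\ell_x$ take the values $1$ and $-1$ at $(0,0,1)$. This proves the first statement, so the $f_x^2$ can be glued. A square root of $\Phi$ would restrict to $\pm f_x$ on $L_x$, with opposite signs on any two lines. This is impossible for three lines.
\end{proof}

In particular $t\geqslant1$, so $q$ is large. We call a rational function {\em small} if it is a quotient of polynomials of degree $O(t)$, and {\em almost all} will mean all but $O(t)$. A small function which vanishes on almost all the lines $L_x$ is zero.

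Choose coordinates over $\F_q$ in which every $x\in A$ has the form $(u,1,v)$, and put $\xi=(a,b,1)$. Then $\ell_x=ua+b+v$ and $M_x=M$, where $M=a^q-a$.

\begin{lemma}\label{web}
There is a quadratic form $\omega$ in $da,db$, with small coefficients, such that on almost every line $L_x$
$$
\omega=Y''\,d\ell_x\,(da-Y\,d\ell_x),
$$
where $Y\in k(a)$ depends on $x$ and $Y''\neq0$.
\end{lemma}

\begin{proof}
Use $a$ and $\ell_x$ as coordinates. Take the square root of $\Phi$ in $k(a)[[\ell_x]]$ with constant term $f_x$, and write
$$
R\sqrt\Phi=M\ell_x+U\ell_x^2+V\ell_x^3+\cdots .
$$
Then $f_xU$ and $f_x^3V$ are polynomials in $a$ of degree at most $q+O(t)$.

Consider an affine node $L_x\cap L_y$, at which $a=\alpha$. The restrictions of $R\sqrt\Phi/(\ell_x\ell_y)$ to the two lines are $M/\ell_y$ and $-M/\ell_x$, which are constant modulo terms of degree $q-1$. So, modulo terms of degree at least five,
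$$
R\sqrt\Phi\equiv\kappa\,\ell_x\ell_y(1+g\,\ell_x\ell_y),
$$
where $\kappa,g\in k$ and $\kappa\ell_y=\kappa\ell_x-(a-\alpha)$. This gives
$$
U=\kappa+g\kappa^{-1}(a-\alpha)^2+\cdots,\qquad V=-2g(a-\alpha)+\cdots .
$$
Therefore
$$
G=U'/M,\qquad H=V/M,\qquad E=(H+UG)/M
$$
are regular at $\alpha$. Their finite poles are thus zeros of $f_x$ and have bounded order, so all three are small. Moreover, $\omega_x=d\ell_x(G\,da+H\,d\ell_x)$ takes the value $2g\,d\ell_x\,d\ell_y$ at the node, which is symmetric in $x$ and $y$. Homogenise the coefficients of the $f_x^4\omega_x$ to a common degree $O(t)$, large enough that they vanish at infinity. Gluing them and dividing by $\Phi^2$ defines $\omega$.

Write $\Phi=\Phi_1\Phi_2^2$, with $\Phi_1$ square-free of degree $2\rho>0$. Since $f_x$ is square-free, $L_x$ meets $\Phi_1=0$ in $\rho$ points, none of which is a node or a zero of $\Phi_2$. The curve $\Phi_1=0$ has fewer than $2\rho^2$ singular points. So almost every $L_x$ contains a non-singular affine point of $\Phi=0$. At such a point $U$ has a simple pole, and so $G\neq0$.

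For these lines put $Y=-H/G$ and $Y_1=E/G$, so that $U=Y+MY_1$. Differentiating gives $Y'-Y_1=M(G-Y_1')$. Since $M$ is not small, both sides are zero. Hence $G=Y''$.
\end{proof}

Write
$$
\omega=\beta\,(db+u_1da)(db+u_2da),
$$
and put $v_i=-au_i-b$ and $x_i=(u_i,1,v_i)$. On almost every $L_x$, one of $x_1,x_2$ equals $x$. If $u_1,u_2$ were in $k(a,b)$ they would be small. We could then find two of these lines with the same index, meeting at an affine node where $u_1,u_2$ are regular, which is absurd. So $K=k(a,b)(u_1)$ is a quadratic extension of $k(a,b)$, and its involution exchanges $x_1$ and $x_2$.

\begin{lemma}\label{conic}
The functions $u_1,u_2$ are not $p$-th powers in $K$. There is a non-singular symmetric matrix $C$ with $C[x_1]=C[x_2]=0$, whose entries are coprime forms in $\xi$ of degree $O(t)$ and are $s$-th powers, for some power $s\geqslant s_0$ of $p$.
\end{lemma}

\begin{proof}
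Put $N=4s_0$. We claim that
\begin{equation}\label{straight}
u_2(a+\epsilon,b-u_2\epsilon)\equiv u_2 \pmod{\epsilon^N},\qquad
(\partial_a-u_2\partial_b)^2\frac1{u_1-u_2}=\beta(u_2-u_1),
\end{equation}
where the first expression is a Taylor series in $\epsilon$. Above almost every $L_x$ there is a curve of the double cover on which $x_2=x$, $u_2-u_1=1/Y$ and $\beta=-YY''$. Both statements hold on these curves. They assert the vanishing of certain elements of $K$ whose norms are small, so they hold identically. They also hold with the indices exchanged.

By (\ref{straight}), the derivation $\partial_a-u_2\partial_b$ kills $u_2$ but not $u_1$. Hence $du_1\wedge du_2\neq0$, which proves the first assertion. We may use $u_1,u_2$ as formal coordinates at a general point of the double cover. Let $\m$ be its maximal ideal. Along the line in (\ref{straight}) both $u_2$ and $v_2$ are constant modulo $\epsilon^N$. So, modulo $\m^N$, $v_2$ is a power series in $u_2$ alone, and likewise $v_1$ is a power series in $u_1$ alone. Substituting $a=-(v_1-v_2)/(u_1-u_2)$ in the second equation of (\ref{straight}) and in its conjugate, we get
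$$
\frac{v_1''}{(v_1'+a)^3}\equiv\beta(u_2-u_1)\equiv-\frac{v_2''}{(v_2'+a)^3}\pmod{\m^{N-2}}.
$$
In particular $v_1''$ and $v_2''$ are units. The tangent line to the formal curve $x_i(u_i)$ is $T_i=(-v_i',\,u_iv_i'-v_i,\,1)$, and the last congruence reads
$$
\Big(\frac{T_1\cdot x_2}{T_2\cdot x_1}\Big)^3\equiv\frac{v_1''}{v_2''}.
$$
A series with constant term $1$ whose cube is $1$ modulo $\m^{3j}$ is itself $1$ modulo $\m^j$, even when $p=3$. So the quotient in brackets is, modulo $\m^{s_0+8}$, a series in $u_1$ times a series in $u_2$. After multiplying $T_i$ by a unit depending only on $u_i$, we have
$$
T_1\cdot x_2\equiv T_2\cdot x_1 \pmod{\m^{s_0+8}}.
$$
The vectors $x_i,x_i',x_i''$ form a basis. Differentiating up to twice in each variable, we find a constant matrix $S$ with $T_1\equiv Sx_1$ and $T_2\equiv S^Tx_2$. Thus $S[x_1]\equiv S[x_2]\equiv0$ modulo $\m^{s_0+4}$. The matrix $S$ is not skew-symmetric, since otherwise the tangents $T_1$ would pass through a fixed point, contrary to $v_1''\neq0$. So $S$ defines a conic.

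A branch which is not inflectional has five-point contact with a unique conic, and this conic is non-degenerate. Let $C$ be this conic, over $K$, for the branch $\epsilon\mapsto x_1(a+\epsilon,b-u_2\epsilon)$. It is the solution of five independent linear equations, which the conic defined by $S$ satisfies modulo $\m^{s_0}$. The same applies to the conjugate of $C$. So $C$ equals its conjugate, and the ratios of its entries are small elements of $k(a,b)$. They are constant modulo $\m^{s_0}$ at a general point, so they are $s$-th powers for some $s\geqslant s_0$. Clearing denominators completes the proof.
\end{proof}

Note that $C[x]=0$ on $L_x$ for almost all $x$. Define
$$
Q=-\adj C,\qquad \Delta=-\det C,\qquad \Gamma=Q[\xi],\qquad B=\xi^TQ\eta,
$$
so that $QC=\Delta I$, $\adj Q=-\Delta C$ and $\det Q=-\Delta^2$. Under differentiation $C$, $Q$, $\Delta$ and $\eta$ behave as constants.

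\begin{lemma}\label{identities}
There are homogeneous rational functions $R_0$ and $\lambda\neq0$, with $\deg R_0\equiv1$ modulo $p$, such that
\begin{gather}
R_0^2\,\Gamma=R^2\Phi,\qquad \lambda^2\Gamma=Q[\eta],\label{squares}\\
C\nabla R_0=\eta+\lambda\xi,\qquad C[\nabla R_0]=2\lambda R_0,\label{grad}\\
C[\xi\times\eta]=R_0(2B-\Delta R_0)=R_0(\Delta R_0-2\lambda\Gamma).\label{cross}
\end{gather}
\end{lemma}

\begin{proof}
We use only lines $L_x$ on which $C[x]=0$ and $\Gamma\neq0$. The map $z\mapsto\xi\times Cz$ on $\xi^\perp$ has trace zero and square $\Gamma$. On $L_x$ it has $x$ as an eigenvector, with eigenvalue $g_x$, say. Then $g_x^2=\Gamma$, and $g_x=-g_y$ at a node. By Lemma~\ref{envelope}, the $f_xg_x$ glue to a form $G$, and $G^2=\Phi\Gamma$. Put $R_0=R\Phi/G$. This has degree $q+1-\deg C$ and satisfies the first equation.

On $L_x$ we have $\nabla R_0=(M_x/g_x)x$, so $E=\xi\times(C\nabla R_0-\eta)$ vanishes there. Hence the entries of $E/R$ are small. Consider a node at which $G\neq0$, with maximal ideal $\m$. Choose coordinates over $k$ in which the two lines are $\xi_1=0$ and $\xi_2=0$, and in which $c_{13}$ and $c_{23}$ vanish at the node. Work in the chart $\xi_3=1$, where $C$ and $\eta$ are constant modulo $\m^3$. The vanishing of $E$ on the two lines gives $c_{12}R_0\equiv-\eta_3\xi_1\xi_2$ modulo $\m^4$. Thus the three entries of $C\nabla R_0-\eta+\eta_3\xi$ lie in $\m^3,\m^3,\m^2$, and those of $E$ lie in $\m^3$. So $E/R$ vanishes at the node. It therefore vanishes on almost all the lines, and $E=0$. This defines $\lambda$.

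Multiplying by $Q$ gives $\Delta\nabla R_0=Q\eta+\lambda Q\xi$, and Euler's formula gives
$$
\Delta R_0=B+\lambda\Gamma.
$$
Comparing the gradient of this equation with the previous one, we obtain $\nabla(\lambda^2\Gamma)=0$. So $\lambda^2\Gamma-Q[\eta]$ is a $p$-th power, and its numerator has degree at most $2q+O(t)$. We also have
$$
B^2-\Gamma\,Q[\eta]=-(\adj Q)[\xi\times\eta]=\Delta\,C[\xi\times\eta].
$$
On almost every $L_x$, both $R_0$ and $C[\xi\times\eta]$ vanish, and hence so does $\lambda^2\Gamma-Q[\eta]$. It vanishes there to order at least three, so it is zero. The remaining equations follow by substitution. Finally $Q[\eta]\neq0$, since it agrees with $\Gamma$ on $\F_q^3$.
\end{proof}

If $C$ is constant then $\Gamma$ is irreducible, so $R$ divides $R_0$ by (\ref{squares}). By (\ref{cross}), $A$ then lies on the conic $C$. From now on we assume that $C$ is not constant. We take $s$ as large as possible, and write $\deg C=es$. Thus $s<q$.

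For an irreducible form $Z$, or the curve it defines, let $\ord_Z$ denote the order along $Z$. If $N$ is a power of $p$, $d<N$ and $G=\sum_{|I|=d}G_I^N\xi^I$, then
\begin{equation}\label{digit}
0\leqslant\ord_ZG-N\min_I\ord_ZG_I\leqslant d.
\end{equation}
Indeed, we may suppose that the minimum is zero, and the $G_I^N$ are Hasse derivatives of $G$ of order $d$.

The {\em height} of a non-zero vector over $k(Z)$ is the degree of the pull-back of a hyperplane, under the map that the vector defines on the non-singular model of $Z$. Thus $\eta$ has height $q\deg Z$. By Gauss's lemma, the heights of the coefficient vectors of polynomials add under multiplication.

\begin{lemma}\label{nocube}
The form $C[\xi\times\eta]$ has no factor of multiplicity three or more. The entries of $Q$ are coprime.
\end{lemma}

\begin{proof}
Suppose $Z^3$ divides $C[\xi\times\eta]$. By (\ref{digit}), $C[X\times\eta]$ vanishes on $Z$ identically in $X$. So over $k(Z)$ the line $\eta$ is a component of the conic $C$. Comparing heights gives $q\leqslant es$, which is false.

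Suppose the least order along $Z$ of an entry of $Q$ is $\nu>0$, so that $\nu\geqslant s$. Then $\ord_ZB\geqslant\nu$ and $\ord_Z\Delta\geqslant2\nu$. By (\ref{digit}), $\ord_Z\Gamma\leqslant\nu+2$, so $\ord_ZR_0\geqslant-\nu/2-1$ by (\ref{squares}). Now (\ref{cross}) gives $\ord_ZC[\xi\times\eta]\geqslant\nu/2-1\geqslant3$, a contradiction.
\end{proof}

For a matrix or a form $F$, let $F^{(s)}$ be obtained by raising its coefficients to the power $s$.

\begin{lemma}\label{degree}
We have $es+2\geqslant0.98\,q/s$. In particular $q/s=O(t)$.
\end{lemma}

\begin{proof}
Write $C=C_0^{(s)}$ and use affine coordinates. Differentiating $C_0[x^{1/s}]=0$ along $L_x$ shows that the two polynomials in $u$
$$
C[(u,1,-au-b)]\quad\mbox{and}\quad(\partial_aC_0-u\,\partial_bC_0)^{(s)}[(u,1,-au-b)]
$$
have a common zero on almost every $L_x$. Their resultant has degree at most $(s+4)(es+2)$, so it suffices to show that it is not zero.

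If it is zero, then $x_i$ lies on $C$ and on $(\partial_aC_0-u_i\partial_bC_0)^{(s)}$, for $i=1,2$. Both conics are defined over $K^s$, and $u_i$ has degree $s>4$ over $K^s$. By B\'ezout's theorem the second is a multiple of the first. So $\partial_aC_0$ and $\partial_bC_0$ are multiples of $C_0$. The ratios of the entries of $C_0$ are then $p$-th powers, contrary to the choice of $s$.
\end{proof}

We can now find the subfield. For vector variables $X=(X_0,\ldots,X_{h-1})$, put
$$
\sigma X=(X_{h-1}^s,X_0^s,\ldots,X_{h-2}^s),\qquad\hat\xi=(\xi,\xi^s,\ldots,\xi^{s^{h-1}}).
$$

\begin{lemma}\label{descent}
We have $q=s^h$ for some $h\geqslant2$. There is a form $\Psi(X)$ over $\F_q$, quadratic in each $X_j$, and a non-zero form $m(\xi)$, such that
$$
\Psi(\sigma X)=\Psi(X)^s,\qquad\Psi(X_0,\xi^s,\ldots,\xi^{s^{h-1}})=m^sQ[X_0].
$$
\end{lemma}

\begin{proof}
Put $r_j=q/s^j$. We construct forms $F_j(X_1,\ldots,X_j)$, quadratic in each variable, whose coefficients are coprime forms in $\xi$ of some degree $e_j$. They will satisfy
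\begin{equation}\label{stage}
F_j(X_1,\ldots,X_{j-1},\xi^{r_j})=J_j\,F_j^{(s)}(\xi,X_1,\ldots,X_{j-1}).
\end{equation}
Here $J_j$ will be a rational function of $\xi$, whose orders are all even and at least $-2$, and whose numerator and denominator have degree at most $r_j/10$. Comparing degrees in (\ref{stage}) then gives
\begin{equation}\label{ej}
(s-1)e_j=2r_j-2-\deg J_j\leqslant2.1\,r_j.
\end{equation}

Define $F_1$ by $F_1^{(s)}(X_1)=Q[X_1]$, so that $e_1=2e$, and put $J_1=F_1(\xi^{r_1})/\Gamma$. By (\ref{squares}), $J_1^s=\lambda^2\Gamma^{1-s}$, so the orders of $J_1$ are even. They are at least $-2$ by Lemma~\ref{nocube} and (\ref{digit}). Along a pole of $J_1$ we have $2Q\xi=\nabla\Gamma=0$, so $\det C_0$ vanishes. The denominator of $J_1$ therefore has degree at most $6e$. Since $\deg J_1=2r_1+2e-2es-2$, this gives $e\leqslant2r_1/s$. The required bounds now follow from Lemma~\ref{degree}.

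Suppose $F_j$ has been constructed and $r=r_j\geqslant s$. We show, for $N=p,p^2,\ldots,s$, that
\begin{equation}\label{level}
F_j/J_j=n^{-N}G^{(N)}(\xi,X_1,\ldots,X_j),
\end{equation}
where $n$ is a rational function and $G$ is quadratic in each of $j+1$ variables, with coprime polynomial coefficients. We use the fact that a non-zero form in $X_j$, with coefficients of degree less than $r'$ in $\xi$, remains non-zero when $\xi^{r'}$ is substituted for $X_j$.

By (\ref{stage}), each third partial derivative of $F_j/J_j$ with respect to $\xi$ vanishes at $X_j=\xi^r$. Its numerator has degree less than $r$, so it is zero. As $F_j/J_j$ is homogeneous of degree congruent to $2$ modulo $p$, this proves (\ref{level}) for $N=p$.

Given (\ref{level}), we have $G^{(N)}(\xi,X_1,\ldots,X_j)=\mu F_j$, where $\mu J_j=n^N$. Here $\mu$ is a polynomial, and its orders are at most two by (\ref{digit}). It follows that $n$ is a polynomial, and that $\mu$ divides the product of the numerator and denominator of $J_j$. So $n$ and the coefficients of $G$ have degree at most $0.3\,r/N$. If $N<s$ then, by (\ref{stage}), the coefficients of $G/n$ become $p$-th powers when its last variable is replaced by $\xi^{r/N}$. The first derivatives of $G/n$ thus vanish under this substitution. Their numerators have degree less than $r/N$, so they are zero. This proves (\ref{level}) for $pN$.

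For $N=s$, put $F_{j+1}=G$, $m_j=\mu$ and $J_{j+1}=n/m_j$. Substituting (\ref{level}) in (\ref{stage}) and taking $s$-th roots of coefficients gives $F_{j+1}(X_1,\ldots,X_j,\xi^{r_{j+1}})=nF_j$, which is (\ref{stage}) for $j+1$. If $J_j$ and $m_j$ have orders $o$ and $i$ along a curve, then $J_{j+1}$ has order $(o+i)/s-i$. This is even. It lies between $0$ and $o/s$ if $o\geqslant0$. If $o=-2$ then $i=2$ and it equals $-2$.

It remains to bound the denominator of $J_{j+1}$. We have
\begin{equation}\label{unwind}
m_1m_2^s\cdots m_j^{s^{j-1}}F_1(X_1)=F_{j+1}^{(s^j)}(\xi^{s^{j-1}},\ldots,\xi^s,\xi,X_1).
\end{equation}
Take the determinant of this quadratic form in $X_1$, and let $Z$ be a pole of $J_{j+1}$. By repeated use of (\ref{digit}), the lowest $j$ digits in base $s$ of its order along $Z$ are at most $6$. This order is $6(1+s+\cdots+s^{j-1})+\ord_Z\det F_1$, and the last term is positive. So the order is at least $s^j$, and $\ord_Z\det F_1\geqslant s^j/2$. As $\det F_1$ has degree $6e$, the denominator has degree at most $24e/s^j\leqslant r_{j+1}/10$.

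The construction stops at an index $h$ with $r_h\leqslant s/3$. By (\ref{ej}), $e_h=0$, so $h\geqslant2$ and $2r_h-2=\deg J_h\leqslant r_h/10$. Hence $r_h=1$ and $J_h$ is a constant, which we make $1$ by rescaling $F_h$. By (\ref{stage}) and (\ref{unwind}), $\Psi(X)=F_h(X_{h-1},\ldots,X_0)$ has the required properties.
\end{proof}

\begin{lemma}\label{squarefree}
We have $\lambda^2=(m^s\Gamma)^{s-1}$, and $\Gamma$ is square-free. There is a form $\Lambda$ with $\Phi=\Gamma\Lambda^2$ and $R_0=R\Lambda$. For every $x\in A$, $C[x]=0$ on $L_x$.
\end{lemma}

\begin{proof}
We have $m^sQ[\eta]=\Psi(\sigma\hat\xi)=(m^s\Gamma)^s$, which gives the formula for $\lambda$. The orders of $\Gamma$ are at most two. If $\ord_Z\Gamma=2$, then $\lambda$, $\Delta$ and $R_0$ have orders at least $s-1$, $s$ and $-1$ along $Z$. By (\ref{cross}), this contradicts Lemma~\ref{nocube}. The other statements follow from (\ref{squares}) and (\ref{cross}).
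\end{proof}

Let $Q_j$ be the matrix of $\Psi$ as a quadratic form in $X_j$, and let $D_j=\det Q_j$. Indices are read modulo $h$. The $D_j$ are permuted by $\sigma$ and are non-zero. If a non-zero form has degree at most $d<s$ in each variable, then substituting $X=\hat\xi$ gives a non-zero form of degree $O(dt)$.

Call $x\in A$ {\em good} if $(\Psi D_0)(\hat\xi)$ is not identically zero on $L_x$. Almost all points are good. Put $\hat L_x=L_x\times L_x^s\times\cdots\times L_x^{s^{h-1}}$. The restriction of $\Psi$ to $\hat L_x$ has zero discriminant with respect to $X_0$, because this is so at $X=\hat\xi$. By symmetry the same holds for each $X_j$, so the restriction is a square.

\begin{lemma}\label{variety}
If $x$ is good, then $\hat L_x$ belongs to an irreducible family, of dimension at least $h$, of products of $h$ lines on which $\Psi$ is a square. Moreover, $D_0D_1$ is a square.
\end{lemma}

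\begin{proof}
Let $\Omega\subset(\mathbb P^2)^h$ be the open set $\Psi\prod_jD_j\neq0$. For $X\in\Omega$ there are two tangents $l_j$ from $X_j$ to the conic $Q_j(X)$. They are defined over $k(\Omega)(\sqrt{\Psi D_j})$. The triples $(X,l_i,l_j)$, for $i\neq j$, form an \'etale cover $\Omega_{ij}$ of degree four. Neither $\Psi D_i$ nor $\Psi D_j$ is a square. So each component of $\Omega_{ij}$ is preserved by the involution $\iota$ which switches both tangents.

Say that a point of $\Omega_{ij}$ is {\em split} if $\Psi$ is a square on $l_i\times l_j$, the other variables being fixed. This is expressed by universal equations in $l_i$, $l_j$ and the coefficients of a biquadratic form. If a component is not entirely split, take the norm of an equation which fails on it. This gives a non-zero form $E(X)$ such that every split point with $E(X)\neq0$ lies on an entirely split component. The degree of $E$ in each variable is bounded by an absolute constant, which we may assume is less than $s_0$.

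Choose a good point $y$ such that $E(\hat\xi)$ is not identically zero on $L_y$, and such that the node $P=L_x\cap L_y$ has $\hat P\in\Omega$. The lines of $\hat L_y$ define a lift of $\hat L_y\cap\Omega$ to $\Omega_{ij}$. This lift consists of split points, so it lies on an entirely split component. Above $\hat P$, the involution $\iota$ exchanges it with the lift of $\hat L_x\cap\Omega$. Therefore
\begin{equation}\label{split}
\mbox{the lift of $\hat L_x\cap\Omega$ and its image under $\iota$ lie on an entirely split component.}
\end{equation}

Now take the \'etale cover of $\Omega$ formed by the tuples $(X,l_0,\ldots,l_{h-1})$, and let $\Omega'$ be the component containing the lift of $\hat L_x\cap\Omega$. Start at a point of $\Omega'$ and move $X_i$ along $l_i$. By (\ref{split}), every $l_j$ remains tangent to $Q_j$, so we stay in $\Omega'$. Moving the variables in turn, we see that $\Psi$ has zero discriminant in each variable on $\prod_jl_j$. So it is a square there. The map from $\Omega'$ which forgets $X$ has fibres of dimension at most $h$, and its image is the required family.

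If $D_0D_1$ is not a square, then $\Omega_{01}$ is connected and so entirely split. A tangent $l_0$ to $Q_0$ then remains tangent when $X_1$ moves along either tangent to $Q_1$. Two such moves take $X_1$ to a general point, so the conic $Q_0$ does not depend on $X_1$. The ratios of the entries of $C$ are then $s^2$-th powers, contrary to the choice of $s$.
\end{proof}

Fix a good point $x$ and change coordinates over $\F_q$ so that $x=(0,0,1)$. Write $X_j=(\tau_j,b_j)$, where $\tau_j$ is a pair of variables, and expand
$$
\Psi=\phi^2+\sum_j(b_j\Psi_j+b_j^2\Psi_{jj})+\cdots,
$$
where the omitted terms involve at least two of the $b_j$. The form $\phi$ is multilinear in $\tau=(\tau_0,\ldots,\tau_{h-1})$. The form $\Psi_j$ is linear in $\tau_j$ and quadratic in the other variables. Define $\tau_j^*$, which is multilinear in the variables other than $\tau_j$, by $\phi=\det(\tau_j^*,\tau_j)$. Let $\delta_j$ be the result of substituting $\tau_j^*$ for $\tau_j$ in $\Psi_j$. It is cubic in each of the other variables, and
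\begin{equation}\label{delta}
D_j=-\delta_j^2/4\quad\mbox{on }\hat L_x .
\end{equation}
In particular $\delta_j\neq0$.

Let $T$ be the space of $h$-tuples $(u_j)$ of binary linear forms such that $\phi$ divides $\sum_ju_j(\tau_j)\Psi_j$. It is invariant under $\sigma$. So it is spanned by the tuples $(u,u^{(s)},\ldots,u^{(s^{h-1})})$, where $u$ runs over an $\F_s$-space $U$ of linear forms on $\F_q^2$, and $\dim_{\F_s}U=\dim_kT$. Let $\mathcal M(\tau)$ be the matrix whose rows are $(u^{(s^j)}(\tau_j))_j$, for $u$ in a basis of $U$. On $\phi=0$, the vector $(\Psi_j)_j$ is in the kernel of $\mathcal M$.

\begin{lemma}\label{linear}
The space $U$ has dimension $h$, and $\det\mathcal M$ is a non-zero constant multiple of $\phi$. Each zero $P$ of the binary form $\phi(\hat\tau_0)$ is rational, and has multiplicity $(s^i-1)/(s-1)$, where $i=\dim\{u\in U\mid u(P)=0\}$.
\end{lemma}

\begin{proof}
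The cone of squares of multilinear forms is smooth at $\phi^2$, and its tangent space consists of multiples of $\phi$. So $T$ contains the tangent space of the family in Lemma~\ref{variety}, and $\dim T\geqslant h$.

Let $\tau$ be general, and suppose that $(u_j)\in T$ satisfies $u_j(\tau_j)=0$ for all $j$. If we let only the $j$-th variable move, then $\phi$ divides $u_j\Psi_j$, and hence $u_j$, since $\delta_j\neq0$. As $\phi(\tau)\neq0$, we get $u_j=0$. So $\dim T=h$ and $\det\mathcal M\neq0$.

An irreducible factor of $\phi$ involving $\tau_j$ does not divide $\Psi_j$, so it divides $\det\mathcal M$. Both $\phi$ and $\det\mathcal M$ are multilinear, so they are proportional. Finally, $\det\mathcal M(\hat\tau_0)$ is a Moore determinant. It is the product of the forms $u(\tau_0)$, taking one from each one-dimensional subspace of $U$.
\end{proof}

\begin{lemma}\label{mconst}
The form $m$ is constant.
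\end{lemma}

\begin{proof}
Call $L_x$ good if $x$ is good. On such a line $m^s\Gamma=\phi(\hat\tau_0)^2$. Let $Z$ be an irreducible factor of $m$, of degree $d=O(t)$.

Suppose that $Z$ does not divide $\Gamma$. The multiplicities in Lemma~\ref{linear} are prime to $p$, so $Z$ meets the good lines only at zeros of $\Gamma$. Such a point is neither a node nor a zero of $\Lambda$. Hence $Z$ does not divide $R_0=R\Lambda$, and by B\'ezout's theorem $R_0$ vanishes at only $O(td)$ places of $k(Z)$. Take an affine chart meeting $Z$, and let $a$ be a coordinate which is separating on $Z$. Since $dR_0/R_0$ has simple poles, the non-zero vector
$$
\kappa=\frac{d\xi}{da}-\frac1{R_0}\frac{dR_0}{da}\,\xi
$$
has height $O(td)$. By Euler's formula, $\kappa\cdot\nabla R_0=0$. On $Z$ we have $\lambda=0$. So (\ref{grad}) says that $\nabla R_0$ is a non-singular point of the conic $C$, with tangent $\eta$. Either the line $\kappa$ is a component of $C$, and then it equals $\eta$, or $\nabla R_0$ is an isolated point of $C\cap\kappa$. In both cases $\eta$ has height $O(td)$, a contradiction.

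Thus every factor of $m$ divides $\Gamma$. The curve $Z$ meets each good line in at least $d/2$ points, none of them a node, and contains $O(td)$ singular points of $\Gamma$. So it meets some good line at a non-singular point of $\Gamma$. There $Q\xi\neq0$ and $Q[\xi]=0$, so $Q$ has rank at least two, and $\Delta\neq0$. This point is a zero of $\phi(\hat\tau_0)$ of multiplicity $s\nu+1$, where $\nu=\ord_Zm$. By Lemma~\ref{linear}, $\nu\equiv1$ modulo $s$, so
$$
\ord_ZD_0(\hat\xi)=3s\nu\equiv3s\pmod{s^2}.
$$
However, by Lemma~\ref{variety}, $D_0$ is the square of a form which is cubic in $X_1$, times a form in $X_2,\ldots,X_{h-1}$. By (\ref{digit}), the same order is congruent to $0$, $2s$, $4s$ or $6s$. This is a contradiction.
\end{proof}

From now on we ignore non-zero constant factors where they play no role. Thus $\Gamma=\Psi(\hat\xi)$, and $\phi(\hat\tau_0)$ divides $f_x$, so its zeros are simple. If $P\in\F_q^2$ is one of them, then $\{u(P)\mid u\in U\}$ is an $\F_s$-hyperplane of $\F_q$. It is the kernel of $z\mapsto\mathrm{Tr}(\mu z)$ for some $\mu\neq0$, where $\mathrm{Tr}$ is the trace to $\F_s$. Therefore
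\begin{equation}\label{kernel}
\ker\mathcal M(\hat P)=\langle(\mu,\mu^s,\ldots,\mu^{s^{h-1}})\rangle .
\end{equation}

\begin{lemma}\label{smooth}
The curve $\Gamma=0$ has no singular point on $L_x$.
\end{lemma}

\begin{proof}
Let $P\in L_x$ be a zero of $\Gamma$. It is rational, so we may take $\xi=(1,a,b)$ with $P$ at the origin. By Lemma~\ref{squarefree}, $b^s$ divides $C[x]$.

Now $(\adj Q)[x]=-\Delta\,C[x]$ is the determinant of the restriction of $Q$ to $b_0=0$. This restriction is $\phi^2+b^s\Psi_1$ modulo $b^{2s}$, where $\tau_j=(1,a^{s^j})$ for $j\geqslant1$. Using (\ref{delta}), we find that
$$
\frac{C[x]}{b^s}\Big|_{b=0}=\frac{\Psi_1(\tau^*)}{\Psi_0(\tau^*)},\qquad\mbox{where }\tau^*=(\tau_0^*,\tau_1,\ldots,\tau_{h-1}).
$$
The vector $(\Psi_j(\tau^*))_j$ is a non-zero vector over $k[a]$ in the kernel of $\mathcal M(\tau^*)$. At $a=0$ the vector $\tau_0^*$ is a non-zero multiple of $P$, since $P$ is a simple zero of $\phi(\hat\tau_0)$. By (\ref{kernel}), all the $\Psi_j(\tau^*)$ have the same order at $a=0$. So the monomial $b^s$ occurs in $C[x]$. Modulo terms of degree $q$ we have $\xi\times\eta\equiv(0,b,-a)$. It follows that $a^2b^s$ occurs in $C[\xi\times\eta]$.

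Suppose that $P$ is singular. Then $\Delta(P)=0$, so $Q(P)$ has rank at most one. The lowest part of $\Gamma$ is therefore $(a+\gamma b)^2$ for some $\gamma\in k$. By Lemma~\ref{squarefree}, the lowest part of $\lambda\Gamma$ is $(a+\gamma b)^{s+1}$ and that of $R_0$ is $b$. By (\ref{cross}), the terms of degree $s+2$ in $C[\xi\times\eta]$ form a linear combination of $a^sb^2$, $b^{s+2}$ and $b(a+\gamma b)^{s+1}$. None of these contains $a^2b^s$.
\end{proof}

Let
$$
W=\{w\in\F_q^2\mid\mathrm{Tr}(u(w))=0\mbox{ for all }u\in U\},
$$
an $\F_s$-space of dimension $h$. Let $\overline W\subset(k^2)^h$ be the span of the vectors $\hat w$, for $w\in W$. We identify it with $W\otimes_{\F_s}k$.

\begin{lemma}\label{theta}
On $\overline W$, the form $\phi$ vanishes and the $\Psi_j$ all restrict to the same form $\theta$. This form has degree $2h-1$ and is irreducible over $\F_q$.
\end{lemma}

\begin{proof}
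On $\overline W$ the all-one vector is in the kernel of $\mathcal M$, so $\phi=0$. By (\ref{kernel}), it spans the kernel at a general point, so the $\Psi_j$ agree. As they are permuted by $\sigma$, the form $\theta$ is defined over $\F_s$. For non-zero $w\in W$, the value $\theta(\hat w)$ is the derivative of $\Gamma$ transverse to $L_x$ at the point $w$, which is non-zero by Lemma~\ref{smooth}.

By the Chevalley--Warning theorem, a form over $\F_s$ of positive degree less than $h$, in $h$ variables, has a non-trivial zero. Since $\theta$ has degree $2h-1$, it is irreducible over $\F_s$. Its irreducible factors over $\F_q$ are conjugate, so their number divides both $h$ and $2h-1$.
\end{proof}

\begin{lemma}\label{two}
We have $h=2$.
\end{lemma}

\begin{proof}
The form $\phi(\hat\tau_0)$ has more than one zero, and by (\ref{kernel}) each zero is spanned by a vector of $W$. So the two coordinates of $\tau_j$ are independent on $\overline W$. It follows that, on $\overline W$,
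$$
\tau_j^*=\kappa_j\tau_j,\qquad\delta_j=\kappa_j\theta,
$$
where $\kappa_j$ is a form over $\F_q$ of degree $h-2$. It is non-zero because the zeros of $\phi(\hat\tau_0)$ are simple. This implies that $\phi$ is irreducible, since a factor of $\phi$ which vanishes on $\overline W$ must involve every $\tau_j$.

Put
$$
N_j=4\phi^2\Psi_{jj}-\Psi_j^2,\qquad\delta_j'=\gcd(\delta_j,N_j),\qquad P_j=\delta_j/\delta_j'.
$$
For $l\neq0$, let $d_l$ be the degree of $P_0$ in $\tau_l$. By symmetry, this is also the degree of $P_j$ in $\tau_{j+l}$. We shall prove that
$$
d_{h-1}=0,\qquad\sum_{l=1}^{h-1}d_l=h-2,\qquad d_l=d_{h-l},\qquad d_l\leqslant1 .
$$
These four statements are incompatible if $h\geqslant3$.

As a form in $\tau_0$, the coefficients of $N_0$ are entries of $\adj Q_0$. Since $\adj Q=-\Delta C$, they become divisible by $\delta_0$ on putting $\tau=\hat\tau_0$. Suppose an irreducible factor $G$ of $P_0$ involves $\tau_{h-1}$, and choose a coefficient of $N_0/\delta_0'$ not divisible by $G$. Their resultant with respect to $\tau_{h-1}$ is a non-zero form in $\tau_1,\ldots,\tau_{h-2}$, of degree at most $24$ in each. At $\tau=\hat\tau_0$ it is non-zero, has degree less than $s^{h-1}$, and is divisible by $G(\hat\tau_0)$. This is impossible, so $d_{h-1}=0$.

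In particular $\delta_j'$ is not constant. On $\overline W$ it divides both $N_j=-\theta^2$ and $\kappa_j\theta$, so it equals $\theta$ by Lemma~\ref{theta}. Hence $P_j$ has total degree $3(h-1)-(2h-1)=h-2$.

Consider the map from $\mathbb P(\overline W)$ to $(\mathbb P^1)^{h-1}$ given by the $\tau_i$ with $i\neq j$. It is an open immersion where $\kappa_j$ and all the $\tau_i$ are non-zero. Indeed, $\tau_j^*$ recovers the missing point of $\mathbb P^1$. There $\det\mathcal M$ has a simple zero, so the kernel of $\mathcal M$ has dimension one and recovers the point of $\mathbb P(\overline W)$. The hypersurface $\theta=0$ is therefore mapped birationally onto its image. Since $\delta_j'$ restricts to the square-free form $\theta$, it is the reduced equation of this image. So the degree of $\delta_j'$ in $\tau_l$ is the degree of the map from $\theta=0$ to $(\mathbb P^1)^{h-2}$ which omits $\tau_j$ and $\tau_l$. This is symmetric in $j$ and $l$, whence $d_l=d_{h-l}$.

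Finally, suppose that $d=d_l\geqslant2$. For $j\neq0,l$, put $b_j=0$ and give $\tau_j$ a general value. Then $\phi$ becomes a non-degenerate bilinear form. Choose affine coordinates $y$ for $\tau_0$ and $z$ for $\tau_l$ such that $\phi=y-z$, and such that $P_0(z)$ and $P_l(y)$ both have degree $d$. Let $V$ be the variety of pairs $(u_0,u_l)$ of linear polynomials such that $\Psi$ is a square on $\{b_0=u_0(y)\}\times\{b_l=u_l(z)\}$. Its tangent vectors at the origin satisfy
$$
u_0(y)\Psi_0(y,y)+u_l(y)\Psi_l(y,y)=0 .
$$
Here $\Psi_0(y,y)$ and $\Psi_l(y,y)$ are non-zero. The elements of $T$ with $u_j(\tau_j)=0$ for $j\neq0,l$ give a two-dimensional space of solutions. So the equation reads $u_l=\gamma u_0$, for a constant $\gamma\neq0$.

Computing a discriminant shows that the tangent to $Q_j$ from the point $(\tau_j,0)$, other than $b_j=0$, has slope $\epsilon_j=\pm4\phi\delta_j/N_j$. By (\ref{split}), these two tangents, for $j=0,l$, form a point of $V$. Suppose that $\epsilon_0$ and $\epsilon_l$ tend to zero as $(y,z)$ tends to $(y_0,z_0)$ along a line. The limiting direction is tangent to $V$, so
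\begin{equation}\label{limit}
y_0=z_0\quad\mbox{and}\quad\epsilon_l/\epsilon_0\to\gamma .
\end{equation}
Writing $\Psi_0=g(z)\phi+\delta_0(z)$, we have
$$
\frac{N_0}{\phi\,\delta_0}=E(z)(y-z)-2g(z)-\frac{\delta_0(z)}{y-z},
$$
where the rational function $E$ has denominator exactly $P_0$. A similar formula holds for $l$. Let $z_0$ be a zero of $P_0$ and $y_0$ a zero of $P_l$. If $y_0\neq z_0$ then both slopes tend to zero, contrary to (\ref{limit}). So we may assume that $P_0=z^d$ and $P_l=y^d$. Approach the origin along $y=\alpha z$, where $\alpha\neq0,1$. Both slopes vanish to order $d-1$, and the limit of $\epsilon_l/\epsilon_0$ is a fixed non-zero constant times $\alpha^d$. This contradicts (\ref{limit}).
\end{proof}

\begin{proof} (of Theorem~\ref{main})
We have seen that $A$ lies on a conic if $C$ is constant. Otherwise $q=s^2$ by Lemma~\ref{two}, and $\Gamma$ has degree $2s+2$ by Lemma~\ref{mconst}. So $e=1$ and $C=\mathcal C(\xi^s)$, where $\mathcal C(X_1)$ is a linear system of conics, which we may take to be defined over $\F_q$. Its general member is non-degenerate and it is not constant, so it has finitely many base points. The value $\Psi(X_0,X_1)$ is the discriminant of the restriction of $\mathcal C(X_1)$ to the line $X_0$.

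The matrix $Q_0(X_1)$ has rank at most one when $\det\mathcal C(X_1)=0$. By symmetry, $Q_1(X_0)$ has rank at most one on the cubic curve $\mathcal E$ consisting of those $X_0$ with $\det\mathcal C(X_0^s)=0$. If the discriminant has rank at most one on a space of binary quadratic forms, then these forms have a common zero. So every line $X_0\in\mathcal E$ passes through a base point, and $\mathcal E$ is a union of lines dual to base points.

Since $h=2$, the form $\kappa_0$ is constant. By Lemma~\ref{theta}, the binary cubic $\delta_0$ is irreducible over $\F_q$. By (\ref{delta}), $\mathcal E$ meets $L_x$ in three distinct points conjugate over $\F_q$. So $\mathcal E$ is dual to three conjugate base points. These lie on a non-degenerate conic and so form a triangle.

Take this triangle as the triangle of reference, with coordinates $z_0,z_1,z_2$ in which the points of $\PG(2,q)$ are $(z,z^q,z^{q^2})$, for $z\in\F_{q^3}^*$. The conics of the system have no square terms, and $\det C$ is proportional to $(\xi_0\xi_1\xi_2)^s$. Since the system is defined over $\F_q$, we have, with indices modulo $3$,
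$$
C=\sum_ic_i\,\xi_{i+j}^s\,z_{i+1}z_{i+2},
$$
for some $j\in\{0,1,2\}$ and non-zero constants $c_i$. By the last statement of Lemma~\ref{squarefree}, the vector $(z_iz_{i+j}^s)_i$ is proportional to $(c_i)_i$ for every point of $A$. So $A$ is contained in a coset of the kernel of $z\mapsto z^{1+sq^j}$ on $\F_{q^3}^*/\F_q^*$.

This group is cyclic of order $(s^2+s+1)(s^2-s+1)$, which divides $s^6-1$. For $j=0$ and $j=2$ the kernel has at most $s+1$ elements, which is too few. So $j=1$, and the kernel has order $s^2-s+1$. Therefore $A$ is contained in a Kestenband arc.
\end{proof}

\section{Smaller arcs.}

The proof is effective, but the constant it produces is small. The arcs on cubic curves show that Theorem~\ref{main} is false for $c>\frac12$. We do not know whether it holds, for large $q$, with every $c<\frac12$. The assumption that $q$ is odd is essential: for $q$ even the two signs in Lemma~\ref{envelope} coincide, and there are many arcs of size $q+2$.

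\end{document}
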